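\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\BH}{\mathrm{BH}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\diag}{\operatorname{diag}}

\title[Butson matrices for a positive proportion of all orders]{Butson Hadamard matrices with any prescribed root order exist for a positive proportion of all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that for every $q\geq 2$ there is a constant $C$ such that $\BH(Cm,q)$ matrices exist for all positive integers $m$ outside a set of density zero. In particular, the orders of $\BH(n,q)$ matrices have positive lower density for every $q$. The main case is that of an odd prime $q$, that is, of generalized Hadamard matrices over $\ZZ_q$, where the known constructions give only $x^{o(1)}$ orders up to $x$.

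We also show that $\BH(Mm,q)$ matrices exist for every $m\leq x$ with a common multiplier $M\leq\exp(O((\log\log x)^2))$, and we extend the constructions of Paley and Miyamoto to roots of unity of odd order.
\end{abstract}
\maketitle

\section{Introduction}
Write $\Omega_q$ for the group of complex $q$th roots of unity, and $\BH(n,q)$ for the set of $n\times n$ matrices $H$ over $\Omega_q$ with $HH^\ast=nI$. These are the Butson Hadamard matrices \cite{Butson}. For $q=2$ they are the real Hadamard matrices. For a prime $q=p$ they are the generalized Hadamard matrices over $\ZZ_p$, which give rise to symmetric transversal designs \cite{Jun}.

The basic problem about these matrices is to decide, for a given $q$, which orders $n$ occur. There are two general obstructions. First, $n$ must be a sum of prime divisors of $q$ \cite{LL}. Second, the determinant imposes conditions on odd $n$, which exclude almost all odd orders \cite{Win}. Further small cases were ruled out by Czifra, Matolcsi and Sz\"oll\H{o}si \cite{CMS}, and Bruzda, Czifra, Nagy and Sz\"oll\H{o}si \cite{BCNS} have recently shown that $\BH(16,15)$ and $\BH(17,15)$ are empty. Such results leave open whether, for odd $q$, Butson matrices of large order are rare or common.

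The known constructions for odd $q$ are very sparse; see \cite{NP} for a survey. Butson \cite{Butson} found $\BH(2^ap^b,p)$ matrices for $a\leq b$, and de~Launey and Dawson \cite{DD} found $\BH(kp^b,p)$ matrices when $k$ is a real Hadamard order and $p^b$ is exponentially large in $k$. If $q$ has two different prime divisors, then there are also many matrices of square order \cite{SWX}. To our knowledge, the published constructions give $x^{o(1)}$ orders up to $x$ when $q$ is an odd prime, and at most $x^{1/2+o(1)}$ orders for any fixed odd $q$.

Much more is known in the real case. Paley's constructions \cite{Pal} give $\gg x/\log x$ orders, and de~Launey and Gordon \cite{DG} improved this by a slowly growing factor. Seberry \cite{Seb} showed that $2^tm$ is a real Hadamard order for some $t=O(\log m)$. The constant was reduced by Craigen \cite{Cr} and others, more recently by Du and Jiang \cite{DJ}, and a bound for $t$ in terms of the iterated logarithm of $m$, claimed by Kolpakov, is reported in \cite{Skew}. We refer to \cite[Section~5.5]{EKLO} for further discussion. These methods rely on the entry $-1$, which is not available when $q$ is odd.

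In this work we show that Butson matrices are common for every $q$. Our main result, Theorem~\ref{main}, states that for every prime $p$ there is a constant $C=2^ap^b$ such that $\BH(Cm,p)$ is nonempty for almost all $m$. Since $\Omega_p\subseteq\Omega_q$ when $p\mid q$, positive density for every $q$ follows in Corollary~\ref{cor}.

In Section~\ref{sec2} we replace the missing sign by the four blocks of Butson's matrix of order $2p$, and obtain analogues of the constructions of Paley and of Miyamoto \cite{Miy}. In Section~\ref{sec3} we introduce polynomial matrices whose lengths can be both multiplied and added, and prove in Theorem~\ref{allm} that every $m$ has a small multiple which is a Butson order. The idea of adding lengths of complementary sequences with symmetric supports is due to Craigen \cite{Cr}, and products of paraunitary matrices are a standard source of such sequences \cite{WMGX}. In Section~\ref{sec4} we prove that a Butson order $n$ can be multiplied by numbers as large as $\exp((\log n)^{A})$, for any fixed $A$, at the cost of a constant factor which does not depend on $A$. Iterating this, and using the Miyamoto-type construction, we find many primes which are Butson orders up to a constant factor. Almost every integer has a large prime factor of this kind, and one more multiplication completes the proof.

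\section{The existence of matrices of Paley and Miyamoto type}\label{sec2}
This section contains the basic tools, and two first applications in Proposition~\ref{paley}. Throughout the paper $p$ is a fixed prime, $\Omega:=\Omega_p$, and all constants may depend on $p$. Let $\cB$ be the set of all $n$ for which $\BH(n,p)$ is nonempty. It is closed under multiplication, by taking Kronecker products. For $n\in\cB$ we denote by $H_n$ some member of $\BH(n,p)$. Put
\[g:=p\ \text{ if $p$ is odd},\qquad g:=1\ \text{ if $p=2$},\qquad \gamma:=2g.\]
We start with a form of Butson's construction \cite{Butson,Jun}.

\begin{lemma}\label{sign}
There exist $P_1,P_2,P_3,P_4\in\BH(g,p)$ with $P_1P_3^\ast+P_2P_4^\ast=0$. In particular, $g,\gamma\in\cB$.
\end{lemma}
\begin{proof}
For $p=2$ take $1,1,1,-1$. For odd $p$, let $\zeta$ generate $\Omega$, let $\nu\in\mathrm{GF}(p)$ be a nonsquare, and let the $(x,y)$ entries of $P_1,\dots,P_4$ be
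\[\zeta^{y^2+2xy},\qquad \zeta^{\nu y^2+2\nu xy+(\nu-1)x^2},\qquad \zeta^{2xy},\qquad \zeta^{2xy+(1-1/\nu)x^2},\]
respectively. Each of these matrices is equivalent to the Fourier matrix. Let $\tau:=\sum_y\zeta^{y^2}$, so that $\sum_y\zeta^{\nu y^2}=-\tau$. Completing the square shows that the $(x,x')$ entries of $P_1P_3^\ast$ and $P_2P_4^\ast$ are $\tau\zeta^{-(x-x')^2}$ and $-\tau\zeta^{-(x-x')^2}$. The four blocks together form a $\BH(\gamma,p)$ matrix.
\end{proof}

We will use square matrices whose entries are Laurent polynomials in $z$ or in $z^{1/2}$. For these, $X^\ast$ is the conjugate transpose with $z$ replaced by $z^{-1}$. We say that $X$ has \emph{weight} $w$ if $XX^\ast=wI$ for a number $w\geq0$. Then $X^\ast X=wI$ as well, and $X=0$ if $w=0$. Define
\begin{equation}\label{box}
X\boxplus Y:=\left[\begin{array}{cc}
X\otimes I\otimes P_1 & I\otimes Y\otimes P_2\\
I\otimes Y^\ast\otimes P_3 & X^\ast\otimes I\otimes P_4
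\end{array}\right].
\end{equation}

\begin{lemma}\label{add}
If $X$ and $Y$ have weights $w$ and $w'$, then $X\boxplus Y$ has weight $g(w+w')$.
\end{lemma}
\begin{proof}
The diagonal blocks of $(X\boxplus Y)(X\boxplus Y)^\ast$ equal $g(w+w')I$, and its upper right block is $X\otimes Y\otimes(P_1P_3^\ast+P_2P_4^\ast)=0$.
\end{proof}

A \emph{weighing matrix} is a matrix of positive weight with entries in $\Omega\cup\{0\}$. The next lemma is a variant of the weaving method \cite{Weave}.

\begin{lemma}\label{weave}
Let $W$ be a weighing matrix of order $n$, whose columns are partitioned into classes of size $K\in\cB$.
\begin{itemize}
\item[(a)] If every row has exactly one nonzero entry in each class, then $n\in\cB$.
\item[(b)] If the rows can be partitioned into pairs, so that every pair has exactly one nonzero entry in each class, then $gn\in\cB$.
\end{itemize}
\end{lemma}
\begin{proof}
For (a), multiply the columns of each class on the right by $H_K$. The result has orthogonal rows, and all of its entries lie in $\Omega$.

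For (b), take the direct sum of $g$ copies of $W$, keeping their classes separate. The copies of a given pair form $\gamma$ rows with disjoint supports, and together they meet every class once. Multiply each such set of rows on the left by $H_\gamma$, and apply (a).
\end{proof}

Suppose that several weighing matrices have the same weight and the same number of classes, and that all of them satisfy the condition on the rows in (a), or all of them that in (b). Then so does their direct sum, if we unite corresponding classes. We call this \emph{merging}. The class sizes add up, and they need not belong to $\cB$ individually.

\begin{proposition}\label{paley}
Let $u\equiv 1\ (\mathrm{mod}\ p)$ be a prime. Then $g\gamma(u+1)\in\cB$. If in addition $u-1\in\cB$, then $g\gamma^2u\in\cB$.
\end{proposition}
\begin{proof}
Let $\chi$ be a multiplicative character of order $p$ of $\mathrm{GF}(u)$. Border the matrix $[\chi(x-y)]$ with a row and a column of ones, and put $0$ in the corner. This gives the well-known generalized conference matrix $E$. It has order $u+1$ and weight $u$, and its zeros are exactly its diagonal entries.

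In $E\boxplus[1]$, let the $i$th column of the left half and the $i$th column of the right half form a class. Every row meets every class once. Merging $g$ copies gives classes of size $\gamma$, and Lemma~\ref{weave}(a) yields $2g^2(u+1)=g\gamma(u+1)\in\cB$.

Now let $u-1\in\cB$. Index $H_{u-1}$ by a set $Z$, and $E$ by $Z\cup\{\alpha,\beta\}$. The matrix
\[W:=(E\otimes P_1)\oplus(E\otimes P_1)\oplus(H_{u-1}\boxplus[1])\]
has order $4gu$ and weight $gu$. Each of its $g\times g$ blocks is either zero or free of zeros. It therefore suffices to define classes and pairs of block columns and block rows, and to split each of them into $g$ classes or pairs according to the position within the block.

For $x\in Z$ and $i\in\{1,2\}$, the class $(x,i)$ consists of column $x$ of the $i$th copy of $E$, and column $x$ of the $i$th half of the third summand. The two columns $\alpha$ form a class, and so do the two columns $\beta$. Row $x$ of the first copy of $E$ meets the classes $\alpha$, $\beta$, and $(y,1)$ for $y\neq x$. Pair it with row $x$ of the lower half of the third summand, which meets $(x,1)$ and every $(y,2)$. Similarly, pair row $x$ of the second copy with row $x$ of the upper half. Finally, pair row $\alpha$ of each copy with row $\beta$ of the other. Every pair meets every class once. Merging $g$ copies of $W$ and using Lemma~\ref{weave}(b), we get $4g^3u=g\gamma^2u\in\cB$.
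\end{proof}

\section{The existence of \texorpdfstring{$\BH(Mm,p)$}{BH(Mm,p)} matrices for all \texorpdfstring{$m$}{m}}\label{sec3}
In this section we set up the polynomial matrices needed later, and derive Theorem~\ref{allm} from them. A \emph{ladder of size $K$ and length $l$} is a $K\times K$ matrix
\[U(z)=U_0+U_1z+\dots+U_{l-1}z^{l-1}\]
of weight $l$, such that every row of every $U_e$ has exactly one nonzero entry, and this entry lies in $\Omega$. The zero matrix and the identity are ladders of lengths $0$ and $1$.

\begin{lemma}\label{lad}
Ladders have the following properties.
\begin{itemize}
\item[(a)] The sizes of the ladders of a given length are closed under addition.
\item[(b)] The lengths of the ladders of a given size are closed under multiplication.
\item[(c)] If $b\in\cB$ and $b\mid K$, then there is a ladder of size $K$ and length $b$.
\item[(d)] If there is a ladder of size $K\in\cB$ and length $l\geq 1$, then $Kl\in\cB$.
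\end{itemize}
\end{lemma}
\begin{proof}
For (a) take direct sums. If $U$ and $V$ have lengths $l$ and $l'$, then the coefficients of $U(z^{l'})V(z)$ are the products $U_eV_{e'}$, which gives (b). For (c) use $H_b\diag(1,z,\dots,z^{b-1})$ and (a). For (d) substitute the cyclic shift matrix of order $l$ for $z$ in $U(z)H_K$.
\end{proof}

Lengths can be added as well. It is important that the extra factor in the length below grows much more slowly with $s$ than the size does.

\begin{lemma}\label{sum}
Let $K\in\cB$ be a multiple of $\gamma$, and let $s=2^j$. If there are ladders of size $K$ and lengths $l_1,\dots,l_s\geq0$, then there is a ladder of size $(\gamma K)^s/\gamma$ and length $g^j\gamma K(l_1+\dots+l_s)$.
\end{lemma}
\begin{proof}
Let $S=-S$ be a finite subset of $\ZZ+\frac12$, and let $G$ be a finite abelian group. Consider a matrix $F=\sum_{e\in S}F_ez^e$ of weight $|G||S|$, where the entries of each $F_e$ lie in $\Omega\cup\{0\}$. We say that $F$ has \emph{type} $(G,S)$ if its index set has a colouring $c$ by $G$ with the following property: every row of every $F_e$ has exactly one nonzero entry among the columns of each colour, and every column has exactly one nonzero entry among the rows of each colour.

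Let $F$ and $F'$ have types $(G,S)$ and $(G,S')$ with colourings $c$ and $c'$, where $S\cap S'=\emptyset$. Then $F\boxplus F'$ has type $(G\times\ZZ_g,S\cup S')$. Indeed, give the index $(i,i',a)$ of either half the colour $(c(i)+c'(i'),a)$. For $e\in S$, the coefficient of $z^e$ is $(F_e\otimes I\otimes P_1)\oplus(F_{-e}^\ast\otimes I\otimes P_4)$, which has the required property. The case $e\in S'$ is similar, and the weight is given by Lemma~\ref{add}.

Put $\sigma_i:=g(l_1+\dots+l_i)$ and $S_i:=\{e\in\ZZ+\frac12\colon \sigma_{i-1}<|e|<\sigma_i\}$. Split $S_i$ into $\gamma$ runs of $l_i$ consecutive elements, starting at $e_1,\dots,e_\gamma$. If $U$ is the $i$th ladder, then
\[\bigl(I_{K/\gamma}\otimes H_\gamma\diag(z^{e_1},\dots,z^{e_\gamma})\bigr)\,U(z)\,H_K\]
involves exactly the exponents in $S_i$, and all entries of its coefficients lie in $\Omega$. Hence it has type $(\ZZ_K,S_i)$, with a bijective colouring. For $l_i=0$ we take the zero matrix.

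Combine these $s$ matrices in pairs by $\boxplus$, and repeat this for $j$ rounds in total. Each round replaces the order $K'$ by $\gamma K'^2$. We obtain a matrix $F$ of order $(\gamma K)^s/\gamma$ and type $(G,S)$, where $|G|=g^jK$ and $S$ consists of $2\sigma_s$ consecutive half-integers. Number the colours $0,\dots,|G|-1$. Then $z^{|G|(\sigma_s-1/2)}F(z^{|G|})\diag(z^{c(i)})$ is a ladder of length $2\sigma_s|G|$.
\end{proof}

\begin{lemma}\label{digits}
For every large $y$ there are a number $\Lambda=g^j\gamma^2\leq(\log y)^{O(1)}$ and a power $\Gamma$ of $\gamma$ with $\gamma^2\leq\Gamma\leq y^{O(1)}$, such that a ladder of size $\Gamma$ and length $\Lambda a$ exists for every integer $0\leq a\leq y$.
\end{lemma}
\begin{proof}
Every such $a$ is a sum of at most $s$ powers of $\gamma$, for some $s=2^j=O(\log y)$. These are lengths of ladders of size $\gamma$ by Lemma~\ref{lad}. Apply Lemma~\ref{sum} with $K=\gamma$, adding zero lengths if necessary.
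\end{proof}

A positive integer is \emph{$y$-smooth} if it has no prime factor larger than $y$. By repeatedly removing a divisor lying in $[Y,yY)$, we see that for $Y>1$ and $k\geq1$,
\begin{equation}\label{greedy}
\text{every $y$-smooth $a\leq Y^k$ is a product of $k$ positive integers less than $yY$.}
\end{equation}
Drappeau and Shao \cite{DS} proved that every large $N$ is a sum of boundedly many squares of $(\log N)^{O(1)}$-smooth numbers. Small $N$ are sums of boundedly many ones, so we have the following.

\begin{lemma}[\cite{DS}]\label{smooth}
There is an absolute constant $s_1$ such that for $x\geq16$ every integer $0\leq N\leq x$ is a sum of at most $s_1$ numbers, each of which is $(\log x)^{s_1}$-smooth.
\end{lemma}

\begin{theorem}\label{allm}
For every large $x$ there is a number $M=2^ap^b\leq\exp(O((\log\log x)^2))$ such that $\BH(Mm,p)$ matrices exist for all $1\leq m\leq x$.
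\end{theorem}
\begin{proof}
Put $y:=\lceil(\log x)^{s_1}\rceil$, and take $\Lambda\leq\sqrt y$ and $\Gamma$ from Lemma~\ref{digits} applied to $y^2$. For $y^2<N\leq x$ let $k:=\lceil\log N/\log y\rceil$, and write $N=\Lambda^{k-1}N_1+N'$ with $0\leq N'<\Lambda^{k-1}<\sqrt N$. By Lemma~\ref{smooth}, \eqref{greedy} and Lemma~\ref{lad}(b), the number $\Lambda N-\Lambda N'=\Lambda^kN_1$ is a sum of at most $s_1$ lengths of ladders of size $\Gamma$.

Start from $N=m$, and repeat this until the remainder is at most $y^2$, when Lemma~\ref{digits} applies. We see that $\Lambda m$ is a sum of $s=2^j=O(\log\log x)$ such lengths, where $s$ depends only on $x$. By Lemmas~\ref{sum} and~\ref{lad}(d), we may take $M=(\gamma\Gamma)^sg^j\Gamma\Lambda$.
\end{proof}

\section{The existence of \texorpdfstring{$\BH(Cm,p)$}{BH(Cm,p)} matrices for almost all \texorpdfstring{$m$}{m}}\label{sec4}
We now turn to Theorem~\ref{main}. The ladders in the last proof have sizes divisible by unbounded powers of $\gamma$, and our first task is to avoid this. We use Linnik's theorem, the Brun--Titchmarsh inequality and the Bombieri--Vinogradov theorem in their standard forms \cite{IK}. Let
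\[\cU:=\{(u+1)/2\colon u\equiv 1\ (\mathrm{mod}\ 12p)\text{ is prime}\},\qquad \cV_\pi:=\{1\}\cup\{v\in\cU\colon \pi\nmid v\},\]
where $\pi\nmid 6p$ is a prime. Every $v\in\cU\cup\{1\}$ satisfies $v\equiv1\ (\mathrm{mod}\ 6p)$, and $\gamma^2v\in\cB$ by Proposition~\ref{paley} and Lemma~\ref{sign}.

\begin{lemma}\label{nt}
The following hold, with constants independent of $\pi$.
\begin{itemize}
\item[(a)] Let $Q\geq2$, and let $\rho\equiv 1\ (\mathrm{mod}\ 6p)$ satisfy $\gcd(2\rho-1,Q)=1$. Then there is a $v\in\cU$ with $v\equiv\rho\ (\mathrm{mod}\ Q)$ and $v\leq Q^{O(1)}$.
\item[(b)] There is a constant $s$ such that for all integers $B\geq2$ and $h\geq1$, every integer $0\leq a<B^h$ is a sum of at most $hs^h$ terms, each of which is a product of $h$ elements of $\cV_\pi\cap[1,B]$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) is Linnik's theorem for the class $2\rho-1$ modulo $12pQ$.

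For (b) we follow Schnirelmann's argument. There are $\gg x/\log x$ primes $u\leq x$ with $u\equiv1\ (\mathrm{mod}\ 12p)$ and $u\not\equiv-1\ (\mathrm{mod}\ \pi)$, for $x\geq x_0$ and uniformly in $\pi$. For bounded $\pi$ this is the prime number theorem for progressions. For larger $\pi$, the excluded class is bounded by the Brun--Titchmarsh inequality if $\pi\leq\sqrt x$, and trivially otherwise. The number $r(n)$ of representations of $n$ as a sum of two primes satisfies $\sum_{n\leq 2x}r(n)^2\ll x^3/(\log x)^4$, see \cite[Chapter~7]{Nat}. By the Cauchy--Schwarz inequality, the Schnirelmann density of $\{1\}\cup(\cV_\pi+\cV_\pi)$ is at least a positive constant. Hence every positive integer is a sum of at most $s$ elements of $\cV_\pi$, for some constant $s$. Now write $a$ in base $B$. Each of its at most $h$ nonzero terms is a product of $h$ integers in $[1,B]$. Write each of these integers as such a sum, and expand.
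\end{proof}

\begin{proposition}\label{long}
For every integer $A\geq1$ there are constants $c$, $y_0$ and $\kappa$, where $\kappa$ is a product of powers of $g$ and $\gamma$, with the following property. Let $y\geq y_0$ be an integer, and let $\pi\leq y$ be a prime not dividing $6p$. Then there are $K\in\cB$ and $T=\kappa T'\leq y^c$, with $K\mid T$ and $\gcd(T',6p\pi)=1$, such that a ladder of size $K$ and length $TN/K$ exists for every integer $0\leq N\leq\exp((\log y)^A)$.
\end{proposition}
\begin{proof}
Take $\Lambda$ and $\Gamma$ from Lemma~\ref{digits}. Put $B:=\lfloor\log y\rfloor$, and let $R\leq 3^B\leq y^2$ be the least common multiple of $\cV_\pi\cap[1,B]$. It is coprime to $6p\pi$. Let $2^t$ be the least power of two exceeding $\Gamma y$. By Lemma~\ref{nt}(a), there are $v,v'\in\cU$ with
\[R\mid v,\qquad v\equiv1\ (\mathrm{mod}\ 2^t\pi),\qquad v'\equiv 1\ (\mathrm{mod}\ \pi v),\qquad \Gamma y<v<v'\leq y^{c_1},\]
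where the integer $c_1$ depends only on $p$. Put $h:=4c_1+3$ and $Y:=y^{h-1}$.

Let $e\in\cV_\pi\cap[1,y]$. There is a ladder of length $\Lambda e$ and size $\Gamma$. Since $\Lambda e$ is $\gamma^2e$ times a power of $g$, Lemma~\ref{lad}(b,c) gives another one of size $\gamma^2e$. The numbers $\Gamma/\gamma^2$ and $e$ are coprime, and their product is less than $v$. Hence, by Lemma~\ref{lad}(a), there are ladders of length $\Lambda e$ and sizes $\gamma^2v$ and $\gamma^2v'$. Fix $s_0=2^{j_0}\geq hs^h$. By Lemmas~\ref{nt}(b) and~\ref{lad}(b), for both of these sizes,
\begin{equation}\label{mid}
\text{$\Lambda^ha$ is a sum of $s_0$ lengths of ladders, for every $0\leq a<y^h$.}
\end{equation}
Put $K_0:=(\gamma^6vv')^{s_0}\in\cB$, and call a number \emph{available} if it is the length of a ladder of size $K_0$. Products of available numbers are available. Since $K_0$ is a multiple of $(\gamma^3v)^{s_0}$ and of $(\gamma^3v')^{s_0}$, \eqref{mid} and Lemma~\ref{sum} show that
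\begin{equation}\label{fac}
\text{$\Lambda_1va$ and $\Lambda_1v'a$ are available for every $0\leq a<y^h$,}
\end{equation}
where $\Lambda_1:=g^{j_0}\gamma^3\Lambda^h\leq(\log y)^{O(1)}$.

Next, let $Y<N\leq\exp((\log y)^A)$, and put $k:=\lceil\log N/\log Y\rceil\geq2$. Then
\[(\Lambda_1vv')^k\leq y^{(2c_1+1)k}=Y^{k/2}\leq Y^{k-1}<N.\]
As $v$ and $v'$ are coprime, $\lfloor N/\Lambda_1^k\rfloor=\alpha v^k+\beta v'^k$ for some integers $0\leq\alpha,\beta\leq N\leq Y^k$. By Lemma~\ref{smooth}, each of $\alpha$ and $\beta$ is a sum of at most $s_1$ numbers which are $y$-smooth. So by \eqref{greedy} and \eqref{fac}, $N$ is a sum of at most $2s_1$ available numbers and a nonnegative remainder less than $\Lambda_1^k$. For large $y$ we have
\[\log\Lambda_1^k\leq\frac{2\log N}{\log Y}\log\Lambda_1\leq\frac{\log N}{\sqrt{\log y}}.\]
Therefore, after at most $2A$ such steps, the remainder is at most $Y$.

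By \eqref{mid}, subtracting $s_0$ further available numbers leaves a remainder less than $\Lambda^h$, and $\Lambda^h\leq B^{c_2}$ for a constant integer $c_2$. By Lemma~\ref{nt}(b), this remainder is a sum of boundedly many products $e_1\cdots e_{c_2}$ with $e_i\in\cV_\pi\cap[1,B]$. Both $\gamma$ and $\gamma^2e_i$ belong to $\cB$ and divide $K_0$, so they are available. We conclude that, for every $N$ in the stated range, $\gamma^{2c_2}N$ is a sum of $s_2=2^{j_2}$ available numbers, where $s_2$ depends only on $A$ and $p$.

Lemma~\ref{sum} now gives the statement with $K:=(\gamma K_0)^{s_2}/\gamma$ and $T:=g^{j_2}\gamma^{2c_2+1}K_0K$. Here $T'$ is a power of $vv'$, and $\kappa$ depends only on $A$ and $p$.
\end{proof}

The lengths produced by Lemma~\ref{sum} are multiples of the size of its input. If we work modulo $z^w-1$, then two lengths can be added without this loss.

\begin{lemma}\label{mirror}
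Let $K,b\in\cB$, suppose that there is a ladder of size $K$ and length $l$, and put $w:=Kl+b$. Then there is a weighing matrix of weight $gw$ with $\gamma w$ column classes of size $2Kb$, whose rows can be paired as in Lemma~\ref{weave}(b).
\end{lemma}
\begin{proof}
Let $U$ be the ladder, write $D_n:=\diag(1,z,\dots,z^{n-1})$, and put
\[X:=D_KU(z^K)H_KD_K,\qquad Y:=D_bH_bD_b,\qquad W:=X\boxplus Y.\]
Each row of $X$ or $X^\ast$ contains $Kl$ monomials in total, with coefficients in $\Omega$ and consecutive exponents. The same holds for $Y$ and $Y^\ast$, with $b$ monomials. The matrix $W$ has weight $gw$ by Lemma~\ref{add}.

Fix a row of $W$, and a column index $a$ of the last tensor factor in \eqref{box}. Consider the exponents which occur in this row, in the $Kb$ columns with index $a$ of the left half. They are distinct modulo $w$, and form a cyclic interval $I_1\subseteq\ZZ_w$ which does not depend on $a$. In the same way the right half gives a cyclic interval $I_2$, and $|I_1|+|I_2|=w$. Choose $t$ with $t-I_2=\ZZ_w\setminus I_1$. Then also $t-I_1=\ZZ_w\setminus I_2$. In this row replace $z$ by $z^{-1}$, and multiply by $z^t$. Doing this in every row gives a matrix $W'$ of weight $gw$.

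Substitute the cyclic shift matrix of order $w$ for $z$ in $W\oplus W'$. We get a weighing matrix, whose rows and columns carry an additional index $r\in\ZZ_w$. For each $(a,r)$ form two classes from the columns with these indices: one from the left half of $W$ and the right half of $W'$, and one from the right half of $W$ and the left half of $W'$. Pair the corresponding rows of $W$ and $W'$. By the choice of $t$, every pair has exactly one nonzero entry in each class.
\end{proof}

Put $L:=g\gamma^5$. The point of the next result is that $L$ does not depend on $\varepsilon$.

\begin{proposition}\label{mult}
For every $\varepsilon\in(0,1)$ there are positive integers $m_0$, $\kappa$ and $\kappa'$, the last two dividing a power of $\gamma$, with the following property. Let $m\geq m_0$ be congruent to $0$ or $1$ modulo $\kappa$, and let $n\in\cB$ be a multiple of $\kappa'$ with $n\geq\exp((\log m)^\varepsilon)$. Then $Lmn\in\cB$.
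\end{proposition}
\begin{proof}
Take $\kappa\in\cB$ from Proposition~\ref{long} with $A:=\lceil3/\varepsilon\rceil$, and put $\kappa':=2\gamma^4\kappa^2$, $w:=\gamma^4m$ and $y_1:=\lceil\exp((\log m)^{\varepsilon/2})\rceil$. In this proof the implied constants may depend on $\varepsilon$. Let $y$ be an integer with $y_1\leq y\leq y_1^{O(1)}$, and let $\pi\leq y$ be a prime not dividing $6p$. Take the corresponding $K$ and $T=\kappa T'$.

Choose $\delta\in\{1,\kappa\}$ with $\delta\equiv m\ (\mathrm{mod}\ \kappa)$. There are residues $\rho_1,\rho_2$ modulo $T'$ with $\delta\rho_1\rho_2\equiv m$, such that $2\rho_1-1$ and $2\rho_2-1$ are units. Indeed, it suffices to take a unit $\rho_1$ which differs from $1/2$ and from $2m/\delta$ modulo every prime divisor of $T'$, and these primes are at least $5$. By Lemma~\ref{nt}(a), there are $v_1,v_2\in\cU$ with
\[v_i\equiv\rho_i\ (\mathrm{mod}\ T'),\qquad v_i\equiv1\ (\mathrm{mod}\ \kappa\pi),\qquad v_i\leq y_1^{O(1)}.\]
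Then $b:=\gamma^4\delta v_1v_2\in\cB$ and $b\equiv w\ (\mathrm{mod}\ T)$. For large $m$ we have $b\leq w\leq\exp((\log y)^A)$. So Proposition~\ref{long} gives a ladder of size $K$ and length $(w-b)/K$, and Lemma~\ref{mirror} gives a weighing matrix of weight $gw$ with $\gamma w$ classes of size $d:=2Kb\leq y_1^{O(1)}$. Note that $d$ is a divisor of $\kappa'$ times a number coprime to $6p\pi$.

Do this first with $y=y_1$ and some fixed $\pi$, and call the class size $d_0$. Then do it with $y=\max\{y_1,d_0\}$ for every prime $\pi\nmid 6p$ dividing $d_0$. The greatest common divisor of all the class sizes obtained divides $\kappa'$, and hence $n$. For large $m$, the number $n$ exceeds the square of the largest class size. It is therefore a nonnegative integer combination of them. Merging the corresponding matrices, we obtain $\gamma w$ classes of size $n\in\cB$. By Lemma~\ref{weave}(b), $g\gamma wn=Lmn\in\cB$.
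\end{proof}

From now on we fix $A:=L^2$ and $\varepsilon:=A^{-3}$, together with the corresponding $m_0$, $\kappa$ and $\kappa'$. Call a prime $u$ \emph{good} if $g\gamma^2u\in\cB$.

\begin{proposition}\label{primes}
For large $x$, the number of good primes in $(x/2,x]$ is
\[\gg\frac{x}{\log x\,\sqrt{\log\log x}}.\]
\end{proposition}
\begin{proof}
Put $x_i:=\exp(\exp(A^i))$, so that $\exp((\log x_i)^\varepsilon)=x_{i-3}$. Let $\mathcal{R}_i$ be the set of primes $r\in(x_{i-1},x_i]$ with $r\equiv1\ (\mathrm{mod}\ \kappa)$. By Mertens' theorem for progressions,
\[\lambda_i:=\sum_{r\in\mathcal{R}_i}\frac1{r-1}=\frac{A^i-A^{i-1}}{\varphi(\kappa)}+O(1).\]
Fix $i_0$ such that $x_{i_0}>\max\{m_0,\gamma\}$ and $\lambda_i\geq1$ for all $i>i_0$. Fix also a power $n_{i_0}\geq x_{i_0}$ of $\gamma$ which is divisible by $\kappa'$. Define $j$ by $x_{j+1}\leq x<x_{j+2}$. Below, $i$ runs over $i_0<i\leq j$.

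Choose any $r_i\in\mathcal{R}_i$, and put $n_i:=Lr_in_{i-1}$. Since $n_{i-1}\geq x_{i-2}$, Proposition~\ref{mult} shows by induction that $n_i\in\cB$. We have
\[\kappa Ln_j=D\prod_ir_i=x^{o(1)},\qquad\text{where}\qquad D:=\kappa L^{j-i_0+1}n_{i_0}\ll A^{j/2}\leq\sqrt{\log\log x}.\]
Let $u\in(x/2,x]$ be a prime with $u\equiv1\ (\mathrm{mod}\ D\prod_ir_i)$. Then $u-1=Lmn_j$, where $\kappa\mid m$ and $m_0\leq m<x_{j+2}$. As $n_j\geq x_{j-1}$, Proposition~\ref{mult} gives $u-1\in\cB$. Since $p\mid L$, the prime $u$ is good by Proposition~\ref{paley}.

It remains to count these primes. For a prime $u\in(x/2,x]$, let $f(u)$ be the number of tuples $(r_i)$ with $D\prod_ir_i\mid u-1$. Different tuples give different moduli, so the Bombieri--Vinogradov theorem yields
\[\sum_uf(u)\gg\frac{x}{\varphi(D)\log x}\prod_i\lambda_i.\]
Here we used that its error term $O(x/(\log x)^3)$ is of smaller order than the right-hand side. Applying the Brun--Titchmarsh inequality to the least common multiple of two such moduli, we get
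\[\sum_uf(u)^2\ll\frac{x}{\varphi(D)\log x}\prod_i(\lambda_i^2+\lambda_i).\]
The product $\prod_i(1+1/\lambda_i)$ is bounded, because $\lambda_i$ grows geometrically. By the Cauchy--Schwarz inequality, $f(u)>0$ for $\gg x/(D\log x)$ primes $u$.
\end{proof}

\begin{theorem}\label{main}
For every prime $p$ there are constants $C=2^ap^b$ and $c>0$ such that $\BH(Cm,p)$ matrices exist for all but $O\bigl(x\exp(-c\sqrt{\log\log x})\bigr)$ positive integers $m\leq x$.
\end{theorem}
\begin{proof}
Fix $t$ with $\kappa'\mid\gamma^t$, and put $C:=g\gamma^{t+2}\kappa L$. Let $x$ be large, and let $\mathcal{P}$ be the set of good primes between $\exp(\sqrt{\log x})$ and $\sqrt x$.

Suppose that $x^{2/3}\leq m\leq x$ is divisible by some $u\in\mathcal{P}$. Then $n:=g\gamma^{t+2}u$ belongs to $\cB$ and is a multiple of $\kappa'$. The number $m':=\kappa m/u$ is a multiple of $\kappa$ lying in $[m_0,\kappa x]$, and $n\geq\exp((\log m')^\varepsilon)$. By Proposition~\ref{mult}, $Cm=Lm'n\in\cB$.

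Summing the estimate of Proposition~\ref{primes} over dyadic intervals gives $\sum_{u\in\mathcal{P}}1/u\gg\sqrt{\log\log x}$. By the upper bound sieve \cite[Theorem~2.2]{HR}, the number of $m\leq x$ with no prime factor in $\mathcal{P}$ is $\ll x\prod_{u\in\mathcal{P}}(1-1/u)$, and the statement follows.
\end{proof}

\begin{corollary}\label{cor}
For every $q\geq2$, the set of those $n$ for which $\BH(n,q)$ matrices exist contains almost all multiples of some constant. In particular, it has positive lower density.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{main} to a prime divisor $p$ of $q$.
\end{proof}

\begin{remark}
By the two obstructions recalled in the introduction, any constant $C$ as in Theorem~\ref{main} must be divisible by $2$ and by $p$. We have not tried to make $C$ explicit, and our proof does not remove the exceptional set. All orders constructed here are multiples of $p$, so the results say nothing about orders coprime to $q$, such as those treated in \cite{BCNS}. The factor $p$ enters only through Lemma~\ref{sign}. This raises the question whether, for $q=15$, four matrices as in that lemma exist in some order coprime to $q$.
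\end{remark}

\section*{Statement of AI use}
This manuscript was written by an AI system. None of its proofs relies on computer calculations.

\end{document}
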